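\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,euscript,bbm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,urlcolor=blue,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbbm{1}}
\newcommand{\BS}{\EuScript{B}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CC}{\mathsf{C}}
\newcommand{\e}{\varepsilon}
\newcommand{\slN}{\mathfrak{sl}_N}
\newcommand{\Hred}{\overline{H}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
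\newcommand{\Homc}{\underline{\Hom}}
\newcommand{\Endc}{\underline{\End}}
\newcommand{\HHH}{\operatorname{HHH}}
\newcommand{\Kos}{\operatorname{Kos}}
\newcommand{\str}{\operatorname{str}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Id}{\operatorname{Id}}

\title{Mutation invariance of Khovanov-Rozansky homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Conway mutation of a knot changes neither its triply graded Khovanov-Rozansky homology nor its reduced $\slN$ homology, for any $N$, over a field of characteristic zero. The main step is a symmetry of the partial trace of a braid down to two strands.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Suppose that a sphere meets a knot $K\subset S^3$ transversely in four points. Cut out one of the balls which it bounds, turn it by one of the three half-turns which permute the four points freely, and glue it back. The resulting knot is called a \emph{mutant} of $K$. Mutants have the same HOMFLY-PT polynomial \cite{LM}. Khovanov and Rozansky categorified this polynomial by a triply graded homology $\HHH$ \cite{KR2,Kh}, and its $\slN$ specializations by bigraded homologies \cite{KR1}. It is a long-standing question whether these theories can tell a knot from its mutants.

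Several partial answers are known. Mackaay and Vaz \cite{MV} computed that $\HHH$ does not separate the Conway and Kinoshita-Terasaka knots. Of the three mutations along a given sphere exactly one, called \emph{positive}, respects the orientations of both tangles. Jaeger \cite{Jae} proved that this mutation preserves reduced $\slN$ homology for odd $N$, and hence also $\HHH$. More is known for Khovanov homology, the case $N=2$. Bloom \cite{Blo} and Wehrli \cite{We2} proved invariance in characteristic $2$. Kotelskiy, Watson and Zibrowius \cite{KWZ1,KWZ2,KWZ3} described the reduced theory by immersed curves, and used them to obtain mutation invariance results over arbitrary fields.

In this paper we treat all three mutations and all $N$. Coefficients are taken in a field of characteristic zero, and $\Hred_N$ denotes reduced $\slN$ homology.

\begin{theorem}\label{thm:HHH}
If $K'$ is a mutant of a knot $K$, then $\HHH(K)\cong\HHH(K')$ as triply graded vector spaces.
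\end{theorem}

\begin{theorem}\label{thm:slN}
If $K'$ is a mutant of a knot $K$, then $\Hred_N(K)\cong \Hred_N(K')$ as bigraded vector spaces, for every $N\geq 2$.
\end{theorem}

\begin{remark}
The new cases are the two non-positive mutations, for $\HHH$ and for all $N\geq 3$, and the positive mutation for even $N\geq 4$. The proof includes $N=2$, but we claim no novelty there.
\end{remark}

\begin{remark}
Some restriction on the number of components is to be expected, since mutation can change the Khovanov homology of a link \cite{We1}. Our isomorphisms are not canonical, and the proof takes traces over a field of characteristic zero. We do not settle the question for integer coefficients, or for unreduced $\slN$ homology.
\end{remark}

For instance, the Khovanov-Rozansky homology of a pretzel or Montesinos knot does not depend on the order of its rational tangles. Also, Greene \cite{Gre} proved that alternating knots with the same oriented branched double cover are related by a sequence of mutations. This gives the following.

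\begin{corollary}
Among alternating knots, $\HHH$ and all $\Hred_N$ are determined by the oriented homeomorphism type of the branched double cover.
\end{corollary}

\subsection{A reformulation}
Let $r(\beta)$ denote a braid word $\beta$ read backwards. Gorsky, Hogancamp, Mellit and Nakagane \cite{GHMN} note that $\beta$ and $r(\beta)$ have the same Khovanov-Rozansky homology. They prove a different symmetry, Serre duality, by first establishing a relative version of it, in which the trace is replaced by a partial trace. Mutation invariance is the relative version of the symmetry $r$.

By a \emph{2-tangle} we mean an oriented tangle in a box, consisting of two arcs which enter at the bottom and leave at the top. It is \emph{pure} if the two left endpoints lie on the same arc. Let $r(T)$ be obtained from $T$ by a half-turn about the horizontal axis in the plane of the page, followed by a reversal of orientation. We write $\cl(T'T)$ for the closure of the composite of two 2-tangles.

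\begin{theorem}\label{thm:reversal}
Let $T$ be a pure 2-tangle and let $T'$ be a 2-tangle which is not pure. Then for all $N\geq 2$ we have
\[
\Hred_N\big(\cl(T'\,T)\big)\cong \Hred_N\big(\cl(T'\,r(T))\big).
\]
\end{theorem}

The proof takes place in a very small category. Let $\BS$ be the additive category generated by the matrix factorizations $\one=\{x,yz\}$ and $B=\{xy,z\}$ of the polynomial $xyz$, with morphisms up to homotopy. It depends on $N$ only through its grading. For $t\in\C^\times$ there is an automorphism $\tau_t$ of $\BS$ which multiplies $x$ by $t$. In \S\ref{sec:twostrands} we attach bounded complexes $C_T$ and $C^\vee_{T'}$ over $\BS$ to diagrams of $T$ and $T'$, and prove that
\[
\Hred_N\big(\cl(T'T)\big)\cong H\,\Homc\big(C_{T'}^\vee,\,C_T\otimes \Kos(z)\big),\qquad\qquad C_{r(T)}\cong\tau_{-1}C_T .
\]
Here $\Kos$ stands for a Koszul complex. A general complex over $\BS$ is not preserved by $\tau_{-1}$. The heart of the paper is the following criterion, which we apply to $C_T\otimes\Kos(y,z)$.

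\begin{theorem}\label{thm:rescale}
Let $(X,d)$ be a bounded complex over $\BS$. Assume that
\begin{enumerate}
\item $X$ lifts to a twisted complex of matrix factorizations (see \S\ref{subsec:twisted}),
\item there are homogeneous elements $a,b,c,u\in\Endc(X)$ such that
\[
[d,a]=x,\qquad [d,b]=y,\qquad [d,c]=z,\qquad [d,u]=ya .
\]
\end{enumerate}
Then $\tau_tX\simeq X$ for all $t\in \C^\times$.
\end{theorem}

\begin{remark}
For $N=2$, the use of the category $\BS$, its relation to factorizations of $xyz$, and the idea that a lifting property constrains the complex of a tangle are due to Kotelskiy, Watson and Zibrowius \cite{KWZ1,KWZ2}. Here we observe that the same category governs every $N$, and we replace the classification of curves by a trace identity. The homotopy $u$ is the one introduced by Gorsky, Hogancamp and Mellit \cite{GHM} to construct tautological classes.
\end{remark}

\subsection{Remark on conventions}
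All of the homology theories above are defined over $\Q$, and their dimensions do not change under extension of scalars. We therefore work over $\C$. We fix $N\geq 2$. Our complexes have a homological degree and an internal degree, called the $q$-degree. The symbol $\Hom$ includes morphisms of all $q$-degrees, while $\Homc$ and $\Endc$ denote hom complexes. Differentials and isomorphisms of complexes have $q$-degree zero. Brackets are supercommutators.

\section{Decategorified story}

\subsection{Mutation and reversal}

\begin{lemma}\label{lem:reduction}
Let $I$ be a knot invariant which does not depend on the orientation. Suppose that $I(\cl(T'T))=I(\cl(T'r(T)))$ whenever $T$ is pure and $T'$ is not. Then $I$ is invariant under all mutations of knots.
\end{lemma}
\begin{proof}
The three half-turns and the identity form a normal subgroup $(\Z/2)^2$ of the mapping class group of a sphere with four marked points \cite[\S 2.2]{FM}. This subgroup is therefore independent of the parametrization of the sphere. Its nontrivial elements correspond to the three ways of dividing the marked points into pairs.

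The sphere cuts the knot into tangles $T$ and $T'$, each consisting of two arcs. Let $\mu_T$ be the involution which exchanges the two ends of each arc of $T$, and define $\mu_{T'}$ similarly. Since a knot is connected, $\mu_T\neq\mu_{T'}$, so the third involution is $\mu_T\mu_{T'}$. Mutation does not change either division into pairs. Hence it is enough to treat $\mu_T$ and $\mu_{T'}$, and by symmetry only $\mu_T$. Parametrize the sphere so that $T$ is a pure 2-tangle. The rest of the knot can be pushed into a box above $T$, where it forms a 2-tangle which is not pure. Now $\mu_T$ is the half-turn about the horizontal axis.
\end{proof}

\subsection{Partial traces}
The \emph{partial closure} of $\beta\in\Br_n$ is obtained by closing its last $n-2$ strands on the right. We need the following form of Alexander's theorem (compare \cite{Jae}).

\begin{lemma}\label{lem:alexander}
Every 2-tangle $T$ is the partial closure of a braid $\beta$, and then $r(T)$ is the partial closure of $r(\beta)$.
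\end{lemma}
\begin{proof}
Take a generic polygonal diagram and a descending edge in it. Cut this edge into pieces, each of which passes only over or only under the rest of the diagram. Replace each piece by an arc which rises vertically from its upper end, goes around the right side of the box, and rises vertically from below to its lower end. This arc is to stay over, respectively under, everything else. We have expressed the tangle by closing some strands of a tangle with one descending edge fewer, and we conclude by induction. The second statement is clear from the diagram.
\end{proof}

This explains why the HOMFLY-PT polynomial is mutation invariant. The partial trace from the Hecke algebra $\mathbb{H}_n$ to $\mathbb{H}_{n-1}$ (see \cite[\S 2.2]{GHMN}) commutes with the anti-involution $r$. Moreover $r$ is the identity on $\mathbb{H}_2$, because this algebra is spanned by $1$ and a single crossing.

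After categorification, $r$ still fixes both indecomposable objects on two strands, but it acts nontrivially on morphisms. In the category $\BS$ it sends the cone of the endomorphism $x+y$ of $B$ to the cone of $-x+y$, and these cones are not homotopy equivalent. So we have to use special properties of the complexes which come from tangles.

\section{Background}

\subsection{Matrix factorizations}
Let $S$ be a graded polynomial ring and let $W\in S$ have $q$-degree $2N+2$. A \emph{factorization} of $W$ is a free graded $S$-module with an additional $\Z/2$-grading and an odd endomorphism $d_0$ of $q$-degree $N+1$, such that $d_0^2=W$. Infinite rank is allowed. Maps between two factorizations form a $\Z/2$-graded complex. Its even homology is the space of morphisms in the \emph{homotopy category}.

We write $\{f,g\}$ for the factorization $S\xrightarrow{f}S\xrightarrow{g}S$ of $fg$. Suppose that $f_1,\ldots,f_m$ is a homogeneous regular sequence and $W=\sum f_ig_i$. Up to isomorphism, the \emph{Koszul factorization} $\bigotimes_i\{f_i,g_i\}$ depends only on $W$ and on the ideal $(f_1,\ldots,f_m)$. Up to shifts, its dual is the Koszul factorization of $-W$ for the same ideal. See \cite{KR1,Ras} for these standard facts.

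\subsection{Twisted complexes}\label{subsec:twisted}
Let $M^h$, $h\in\Z$, be factorizations of $W$, almost all zero. Put $M=\bigoplus_h M^h$, where the parity of $M^h$ is shifted by $h$ and its differential is multiplied by $(-1)^h$. A \emph{twisted complex} structure on $M$ is an odd endomorphism
\[
D=d_0+d_1+d_2+\cdots,\qquad d_j(M^h)\subset M^{h+j},\qquad D^2=W .
\]
In this situation $(M^\bullet,d_1)$ is a complex over the homotopy category. We say that $(M,D)$ \emph{lifts} this complex, and any complex isomorphic to it. For example, an honest complex of factorizations is a twisted complex with $d_j=0$ for $j\geq 2$.

As in any dg category, the terms of a bounded one-sided twisted complex can be replaced by homotopy equivalent ones (see \cite{BK}). The new $d_1$ represents the old one, transported along the chosen equivalences.

\subsection{Khovanov-Rozansky homology}\label{subsec:KR}
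We use the construction of \cite{KR1} in its equivariant form \cite{Kra,Wu}, specialized to the potential
\[
P(\mathsf{x})=\frac{\mathsf{x}^{N+1}}{N+1}+p_1\frac{\mathsf{x}^2}{2}+p_0\mathsf{x},\qquad \deg \mathsf{x}=2,\quad \deg p_1=2N-2,\quad \deg p_0=2N .
\]
Every edge of a diagram carries one or more variables of $q$-degree $2$, and every endpoint has its own variable. An arc from $x_1'$ to $x_1$ is assigned the Koszul factorization of $P(x_1)-P(x_1')$ for the ideal $(x_1-x_1')$. For two strands with incoming variables $x_1',x_2'$ and outgoing variables $x_1,x_2$, put
\[
S=\C[x_1,x_2,x_1',x_2',p_1,p_0],\qquad W=P(x_1)+P(x_2)-P(x_1')-P(x_2').
\]
Let $\widehat\one$ and $\widehat B$ be the Koszul factorizations of $W$ for the ideals
\[
(x_1-x_1',\ x_2-x_2')\qquad\text{and}\qquad (x_1+x_2-x_1'-x_2',\ x_1x_2-x_1'x_2').
\]
With the usual shift of $\widehat B$, there are maps $\widehat\one\to\widehat B$ and $\widehat B\to\widehat\one$ of $q$-degree $1$ whose composites are homotopic to $x_1-x_2'$. A crossing is assigned the two-term complex given by one of these maps, with shifts, according to its sign.

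For a diagram $T$, let $\widehat C_T$ be the tensor product of the local pieces. It is an honest complex of factorizations over the ring generated by $p_1,p_0$ and the boundary variables. Its terms are sums of resolutions of $T$.

We need the following decompositions in the homotopy category, proved in \cite{KR1} and equivariantly in \cite{Kra,Wu}. Let $\widehat B_i$ be a copy of $\widehat B$ on strands $i$ and $i+1$, and let $[m]$ indicate a sum of $m$ copies with shifted $q$-degrees.
\begin{enumerate}
\item A disjoint circle can be replaced by a factor $[N]$ and a parity shift.
\item Closing the right strand of $\widehat B$ gives $[N-1]$ times an arc, with a parity shift.
\item $\widehat B_i\widehat B_i\simeq[2]\widehat B_i$.
\item $\widehat B_i\widehat B_{i-1}\widehat B_i\oplus \widehat B_{i-1}\simeq \widehat B_{i-1}\widehat B_i\widehat B_{i-1}\oplus\widehat B_i$.
\end{enumerate}

For a knot diagram, take the $d_0$-homology of each term of its complex. We obtain a complex $\CC$ of graded modules. Setting $p_1=p_0=0$ in $\CC$ gives the complex of \cite{KR1}. If $x_1$ is the variable at a base point, then by definition
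\begin{equation}\label{eq:reduced}
\Hred_N(K)=H\big(\CC/(x_1,p_1,p_0)\CC\big),
\end{equation}
up to an overall shift. This shift is the same for the diagrams that we compare, and we suppress it.

Finally, for a knot, $\HHH(K)$ is the tensor product of the homology of the unknot with a finite-dimensional triply graded space $\Hred{}^{i,j,k}(K)$; see \cite{Ras}. In the grading conventions of that paper one has the following.

\begin{theorem}[{\cite[Theorem 1]{Ras}}]\label{thm:ras}
For a knot $K$ and all sufficiently large $N$,
\[
\Hred{}_N^{I,J}(K)\cong\bigoplus_{i+Nj=I,\ (k-j)/2=J}\Hred{}^{i,j,k}(K).
\]
\end{theorem}

\section{Partial traces to two strands}\label{sec:twostrands}

\subsection{The two-strand category}
Let $A=\C[x,y,z]$, with $\deg x=\deg y=2$ and $\deg z=2N-2$.

\begin{definition}
Let $\BS$ be the full subcategory of the homotopy category of factorizations of $xyz$ over $A$ whose objects are the finite sums of $q$-shifts of $\one=\{x,yz\}$ and $B=\{xy,z\}$.
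\end{definition}

\begin{lemma}\label{lem:homs}
The complexes of maps between objects of $\BS$ have no odd homology. Moreover
\[
\End(\one)=A/(x,yz),\qquad \End(B)=A/(xy,z),
\]
while $\Hom(\one,B)$ and $\Hom(B,\one)$ are free of rank one over $A/(x,z)$. They have generators $s_+$ and $s_-$ with $s_+s_-=y$ and $s_-s_+=y$.
\end{lemma}
\begin{proof}
A cycle in the complex of maps from $\{f,g\}$ to $\{f',g'\}$ is determined by either one of its two components. This identifies the even and odd homology with
\[
\{v\in A: f\mid f'v\}/(f,g')\qquad\text{and}\qquad \{v\in A: f\mid g'v\}/(f,f'),
\]
and composition of even classes corresponds to multiplication. The second quotient vanishes in all four cases. The first is as stated, with $s_+$ and $s_-$ represented by $v=1$ and $v=y$.
\end{proof}

We shift $B$ so that $s_\pm$ have $q$-degree $1$. By the lemma, for each $t\in\C^\times$ there is an automorphism $\tau_t$ of $\BS$ which fixes the objects and $y,z,s_\pm$, and sends $x$ to $tx$. Let $\BS[e]$ be obtained by tensoring all morphism spaces with $\C[e]$, where $\deg e=2$. Both $\BS$ and $\BS[e]$ are Krull-Schmidt categories.

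We now introduce coordinates on the ring $S$ of \S\ref{subsec:KR}. Define $x,y,e,\e$ by
\begin{equation}\label{eq:coords}
\begin{aligned}
2x_1&=e+\e+x+y, &\qquad 2x_1'&=e-\e-x+y,\\
2x_2&=e+\e-x-y, &\qquad 2x_2'&=e-\e+x-y.
\end{aligned}
\end{equation}
The restriction of $W$ to $\e=0$ vanishes when $x=0$ and when $y=0$. Define $z$ to be its quotient by $xy$, and then define $g$ by
\[
W=xyz+\e g .
\]
Looking at the coefficients of $p_1$ and $p_0$ in $W$, we find that $z-p_1\in\C[x,y,e]$ and that $g-2p_0$ does not involve $p_0$. Therefore
\[
S=\C[x,y,z,e,\e,g].
\]
This is the reason for introducing $p_1$ and $p_0$.

\begin{lemma}\label{lem:knorrer}
The finite sums of $q$-shifts of $\widehat\one$ and $\widehat B$ form a full subcategory of the homotopy category which is equivalent to $\BS[e]$. The variables $\e$ and $g$ act on it by zero.
\end{lemma}
\begin{proof}
The ideals defining $\widehat\one$ and $\widehat B$ are $(x,\e)$ and $(xy,\e)$. Hence
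\[
\widehat Q\cong Q\otimes_\C\C[e]\otimes_\C\{\e,g\},\qquad Q\in\{\one,B\},
\]
where the last factor is taken over $\C[\e,g]$. The endomorphism complex of that factor has homology $\C$, spanned by the identity. The lemma follows from the K\"unneth formula. (This is Kn\"orrer periodicity \cite{Kn}.)
\end{proof}

In particular, the maps which define the crossings are nonzero multiples of $s_\pm$.

\subsection{The complex of a tangle}
From now on every 2-tangle is presented as the partial closure of a braid, by Lemma \ref{lem:alexander}.

\begin{lemma}\label{lem:terms}
Let $T$ be a 2-tangle. After an overall parity shift, each term of $\widehat C_T$ is homotopy equivalent to an object of $\BS[e]$.
\end{lemma}
\begin{proof}
We use the same induction as for the partial traces of Soergel bimodules in \cite{GHMN}. A resolution of a braid on $n$ strands is a word in the $\widehat B_i$. If $\widehat B_{n-1}$ occurs twice, then after commuting distant letters the word contains $\widehat B_i\widehat B_i$ or $\widehat B_i\widehat B_{i-1}\widehat B_i$ for some $i$. To see this, take a closest pair of equal letters with only smaller letters between them.

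By decompositions (3) and (4), and induction on the sum of the indices, every word is thus a summand of a sum of words in which $\widehat B_{n-1}$ occurs at most once. By (1) and (2), closing the last strand of such a word gives a sum of words on $n-1$ strands, always with one parity shift. We continue down to two strands and apply (3) once more. Finally, a summand of an object of $\BS[e]$ is again in $\BS[e]$, by the Krull-Schmidt property.
\end{proof}

\begin{definition}
We regard $\widehat C_T$ as a bounded complex over $\BS[e]$, and let $C_T$ be the complex over $\BS$ obtained by setting $e=0$.
\end{definition}

\begin{lemma}\label{lem:lift}
The complex $C_T$ is lifted by an honest complex of factorizations of $xyz$.
\end{lemma}
\begin{proof}
For a factorization $M$ of $W$, regard $\Phi(M)=M/(e,\e)M$ as a factorization of $xyz$ over $A$. The complex $\{0,g\}$ over $\C[g]$ is homotopy equivalent, as a complex of vector spaces, to a one-dimensional space. By the proof of Lemma \ref{lem:knorrer}, it follows that the restriction of $\Phi$ to $\BS[e]$ is reduction modulo $e$, up to a fixed shift. So a shift of the honest complex $\Phi(\widehat C_T)$ lifts $C_T$.
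\end{proof}

\begin{lemma}\label{lem:reverse}
We have $C_{r(T)}\cong\tau_{-1}C_T$. Also, $\Hred_N(K)$ does not depend on the orientation of $K$.
\end{lemma}
\begin{proof}
Let $\iota(M,d_0)=(M,\sqrt{-1}\,d_0)$. This is an equivalence from factorizations of a potential to factorizations of its negative. It commutes with tensor products, and it takes a Koszul factorization to a Koszul factorization for the same ideal.

Label corresponding edges of $T$ and $r(T)$ by the same variables. At each crossing, reversal negates the potential and preserves the ideals of the two resolutions. The map between the resolutions is unique up to homotopy and a nonzero scalar, by Lemma \ref{lem:knorrer}. Thus $\iota$ takes the complex of each crossing, and of each arc, to that of its reverse. Consequently $\widehat C_{r(T)}\cong\iota\widehat C_T$ as complexes over the homotopy category. The same holds for a closed braid, where $\iota$ does not affect $d_0$-homology. This proves the second statement.

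To return to the standard labels on the boundary of $r(T)$, we exchange $x_i$ with $x_i'$. This negates $x$, $\e$ and $W$, and fixes $y$ and $e$; hence it fixes $z$ and $g$. Combined with $\iota$, it gives an autoequivalence of $\BS[e]$ which preserves the isomorphism classes of $\widehat\one$ and $\widehat B$. It multiplies $s_+$ and $s_-$ by scalars, whose product is $1$ because $s_+s_-=y$. Rescaling the identification of $\widehat B$ with its image makes both scalars equal to $1$. The autoequivalence is then $\tau_{-1}$.
\end{proof}

\subsection{Homotopies}
The next lemma uses the familiar dot-sliding homotopies (see \cite{Ras,GH}), together with the second order homotopy of \cite{GHM}.

\begin{lemma}\label{lem:homotopies}
If a 2-tangle $T$ is not pure, then $y$ is null-homotopic on the complex $\widehat C_T$ over $\BS[e]$. If $T$ is pure, then there are homogeneous $a,u\in\Endc(\widehat C_T)$ with $[d,a]=x$ and $[d,u]=ya$.
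\end{lemma}
\begin{proof}
All identities are between morphisms in the homotopy category of factorizations. There, different variables on the same edge act in the same way.

Consider a crossing, at which one strand runs from the variable $v$ to $v^+$ and the other from $w$ to $w^+$. Let $\xi$ be the map $s_\pm$ which goes against the differential of this crossing. Lemmas \ref{lem:homs} and \ref{lem:knorrer}, applied to the crossing, show that after rescaling $\xi$ we have
\begin{equation}\label{eq:xi}
[d,\xi]=v^+-v,\qquad [d,-\xi]=w^+-w,\qquad (v+v^+)\,\xi=(w+w^+)\,\xi .
\end{equation}
Indeed, these are the local relations $s_\pm s_\mp=y$, $\e=0$ and $xs_\pm=0$. Assign $\xi$ to the passage of the first strand through the crossing, and $-\xi$ to the passage of the second.

Follow the $i$-th arc of $T$, for $i=1,2$. Let $v_0,\ldots,v_m$ be its successive variables and let $\eta_1,\ldots,\eta_m$ be the operators assigned to its passages. Then $[d,\eta_j]=v_j-v_{j-1}$. The elements $a_i=\sum_j\eta_j$ and $u_i=\sum_{j<k}\eta_j\eta_k$ satisfy
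\[
[d,a_i]=v_m-v_0,\qquad [d,u_i]=\sum_j(v_{j-1}+v_j)\eta_j-(v_0+v_m)a_i .
\]
Since $x_1-x_2'=y+\e$ and $\e$ acts by zero, the first statement follows.

Now let $T$ be pure, so that $[d,a_1]=x_1-x_1'=x$. Each crossing is passed exactly twice, so $a_1+a_2=0$. For the same reason, and by the last identity in \eqref{eq:xi}, the sums over $j$ cancel in $[d,u_1+u_2]$. Hence
\[
[d,u_1+u_2]=-(x_1+x_1'-x_2-x_2')\,a_1=-2ya_1 .
\]
We take $a=a_1$ and $u=-(u_1+u_2)/2$.
\end{proof}

\subsection{Gluing}
Let $T$ be pure, let $T'$ be not pure, and put $K=\cl(T'T)$. In this diagram $T'$ has incoming variables $x_1,x_2$ and outgoing variables $x_1',x_2'$, so its potential is $-W$. By Lemma \ref{lem:terms}, the terms of its complex are, up to shifts, sums of the duals of $\widehat\one$ and $\widehat B$. Dualizing, we obtain a bounded complex $\widehat C_{T'}^\vee$ over $\BS[e]$ such that the complex $\CC$ of $K$ is
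\begin{equation}\label{eq:closed}
\CC\cong\Homc_{\BS[e]}\big(\widehat C_{T'}^\vee,\widehat C_T\big).
\end{equation}
Let $C^\vee_{T'}$ be its reduction modulo $e$. By Lemma \ref{lem:homotopies}, $y$ is null-homotopic on $\widehat C^\vee_{T'}$ and on $C^\vee_{T'}$.

If an element of $q$-degree $2$ is null-homotopic on a complex, then its cone is the sum of that complex and a shifted copy. Tensoring with the Koszul complex of such an element therefore multiplies the Poincar\'e series by $1+h^{-1}q^2$, where $h$ records homological degree.

\begin{theorem}\label{thm:gluing}
There is an isomorphism of bigraded vector spaces
\[
\Hred_N(K)\cong H\,\Homc_{\BS}\big(C_{T'}^\vee,\,C_T\otimes \Kos(z)\big).
\]
\end{theorem}
\begin{proof}
Place the base point at $x_1$. By Lemma \ref{lem:terms} and decompositions (1)--(3), each resolution of $K$ is equivalent to a sum of circles through the base point. So each term of $\CC$ is free over
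\[
\C[x_1,p_1,p_0]/(x_1^N+p_1x_1+p_0)=\C[x_1,p_1].
\]
By \eqref{eq:reduced}, $\Hred_N(K)$ is then the homology of $\CC\otimes\Kos(x_1,p_1)$.

On the other hand, \eqref{eq:closed} shows that $\CC$ is a complex of $\C[x,y,z,e]$-modules which are free over $\C[e]$. So the right hand side of the theorem is the homology of $\CC\otimes\Kos(e,z)$.

The variable $x_1$ acts on $\CC$ as $(e+x+y)/2$, and $p_1-z\in\C[x,y,e]$. Thus $(x,y,x_1,p_1)$ and $(x,y,e,z)$ are two systems of homogeneous coordinates on $\C[x,y,z,e]$. Their Koszul complexes are minimal free resolutions of $\C$, hence isomorphic. This gives
\[
\CC\otimes\Kos(x,y)\otimes\Kos(x_1,p_1)\cong \CC\otimes\Kos(x,y)\otimes\Kos(e,z).
\]
By Lemma \ref{lem:homotopies}, both $x$ and $y$ have $\C[x,y,z,e]$-linear null-homotopies on $\CC$. So on either side $\Kos(x,y)$ multiplies the Poincar\'e polynomial by $(1+h^{-1}q^2)^2$. Cancelling this factor proves the theorem.
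\end{proof}

\section{Rescaling complexes}\label{sec:rescale}

In this section we prove Theorem \ref{thm:rescale}. We attach an integer $n(Z)$ to each indecomposable summand $Z$ of $X$. A duality argument shows that $Z$ is preserved by $\tau_t$ if $n(Z)=0$, and a trace identity shows that $n(Z)$ does vanish.

\subsection{Three branches}
The \emph{constant term} of a morphism in $\BS$ is its class modulo the ideal generated by $x,y,z,s_\pm$. A complex is \emph{minimal} if its differential has zero constant term. By Gaussian elimination and the Krull-Schmidt property, $X$ is the direct sum of a contractible complex and finitely many minimal indecomposable complexes.

For the rest of this section we fix one minimal indecomposable summand $(Z,d)$. Composing $a,b,c,u$ with the inclusion and the projection, we obtain elements of $\Endc(Z)$ which satisfy the same four equations. We denote them by the same letters. Put
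\[
E=H\,\Endc(Z),\qquad\qquad H_Q=H\,\Homc(Q,Z)\quad\text{for } Q\in\{\one,B\}.
\]
These are finitely generated $A$-modules annihilated by $x,y,z$, so they are finite-dimensional. Below, the supertrace $\str$ and the Euler characteristic $\chi$ are taken with respect to the homological degree.

\begin{lemma}\label{lem:local}
There is a homomorphism $\lambda:E\to\C$ whose kernel $J$ is nilpotent and contains all elements of nonzero homological degree. If $H$ is a finite-dimensional graded $E$-module and $f\in E$ has homological degree zero, then
\[
\str(f|H)=\lambda(f)\,\chi(H).
\]
\end{lemma}
\begin{proof}
The part of $E$ in bidegree $(0,0)$ is local, since $Z$ is indecomposable. A bihomogeneous element of any other bidegree is nilpotent. Hence the non-invertible bihomogeneous elements span an ideal $J$ of codimension one. It is the unique maximal bigraded left ideal, so it is nilpotent by Nakayama's lemma. The formula holds because $f-\lambda(f)$ is nilpotent.
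\end{proof}

Write $Z=(V_\one\otimes\one)\oplus(V_B\otimes B)$, with bigraded multiplicity spaces, and put $V=V_\one\oplus V_B$. Each $f\in\Endc(Z)$ has three \emph{branches}
\[
f_x\in\End(V_B)[x],\qquad f_y\in\End(V)[s],\qquad f_z\in\End(V_\one)[z].
\]
To get $f_x$ we set $\one$ and $y$ to zero, and to get $f_z$ we set $B$ and $y$ to zero. To get $f_y$ we put $x=z=0$, $s_\pm=s$ and $y=s^2$. The coefficient of $s^j$ in $f_y$ preserves the two summands of $V$ if $j$ is even, and exchanges them if $j$ is odd. We impose this condition on all polynomials and Laurent polynomials in $s$.

By Lemma \ref{lem:homs}, the map $f\mapsto(f_x,f_y,f_z)$ is an algebra isomorphism from $\Endc(Z)$ onto the algebra of triples such that
\begin{equation}\label{eq:match}
f_y(0)=f_z(0)\oplus f_x(0).
\end{equation}
Descriptions of this kind are standard for nodal algebras; see \cite{BD}.

Since $Z$ is minimal, we can write $d_x=x\ell+O(x^2)$ with $\ell\in\End(V_B)$. The equations $d^2=0$ and $[d,a]=x$ give
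\begin{equation}\label{eq:ell}
\ell^2=0,\qquad [\ell,a_x(0)]=1 .
\end{equation}

\begin{definition}
Let $H_x=\ker\ell=\operatorname{im}\ell\subset V_B$, and let $n(Z)=\chi(H_x)$.
\end{definition}

If $[d,f]_x=0$, then $f_x(0)$ supercommutes with $\ell$ and so acts on $H_x$. Such elements $f$ form a subalgebra of $\Endc(Z)$. It contains all chain maps. It also contains $b$, $c$ and $u$, because $y$ and $z$ vanish on this branch. Null-homotopic maps have zero constant term, so $H_x$ is an $E$-module.

\begin{remark}
In the language of \cite{KWZ1}, $Z$ is a closed curve with a local system on a four-punctured sphere, and $n(Z)$ is a winding number of this curve. We will not use this picture.
\end{remark}

\subsection{Duality}
Let $\mathfrak{g}_\one$ and $\mathfrak{g}_B$ be the algebras of endomorphisms of $V_\one$ and $V_B$ of bidegree $(0,0)$, and let $\mathfrak{g}=\mathfrak{g}_\one\oplus\mathfrak{g}_B$. Each carries the nondegenerate symmetric form $\str(fg)$. Let
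\[
L_x\subset\mathfrak{g}_B,\qquad L_y\subset\mathfrak{g},\qquad L_z\subset\mathfrak{g}_\one
\]
consist of the constant terms of the polynomials of bidegree $(0,0)$ which commute with $d_x$, $d_y$ and $d_z$, respectively. The next lemma is a concrete form of Serre duality for torsion complexes on a line.

\begin{lemma}\label{lem:lagrangian}
Each of $L_x$, $L_y$, $L_z$ is its own orthogonal complement.
\end{lemma}
\begin{proof}
Consider one branch, and let $\CK$ be the complex of Laurent polynomials of $q$-degree zero on this branch. It is finite-dimensional. It is acyclic, since the identity is the boundary of $x^{-1}a_x$, of $s^{-2}b_y$ or of $z^{-1}c_z$.

The constant term of $\str(fg)$ pairs $\CK^n$ perfectly with $\CK^{-n}$, and the differential is self-adjoint up to sign. So the orthogonal complement of the space of cycles $U\subset\CK^0$ is the space of boundaries, which is $U$ again.

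Let $\CK_{\geq0}\subset\CK^0$ be the subspace of polynomials, and let $\CK_{>0}$ consist of those with zero constant term. These subspaces are orthogonal complements of each other. Therefore
\[
\big((U\cap\CK_{\geq0})+\CK_{>0}\big)^\perp=(U+\CK_{>0})\cap\CK_{\geq0}=(U\cap\CK_{\geq0})+\CK_{>0}.
\]
Passing to $\CK_{\geq0}/\CK_{>0}$ gives the lemma.
\end{proof}

\begin{proposition}\label{prop:obstruction}
If $n(Z)=0$, then $\tau_tZ\cong Z$ for all $t\in\C^\times$.
\end{proposition}
\begin{proof}
Let $\vartheta$ be the derivative of $\tau_t$ at $t=1$. It is a derivation of $\Endc(Z)$, equal to $x\partial_x$ on the first branch and to zero on the other two. We first find an element $G\in\Endc(Z)$ of bidegree $(0,0)$ with
\begin{equation}\label{eq:G}
[G,d]=\vartheta d .
\end{equation}

Put $G_x=(\partial_xd_x)\,a_x$. Since $\partial_xd_x$ anticommutes with $d_x$, we have $[G_x,d_x]=x\,\partial_xd_x$. The constant term of $G_x$ is $\nu=\ell\, a_x(0)\in\mathfrak{g}_B$. By \eqref{eq:ell}, it is a projection onto $H_x$.

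By \eqref{eq:match}, any element of $L_y\cap(L_z\oplus L_x)$ is the constant term of a chain map $f:Z\to Z$. Its pairing with $\nu$ equals
\[
\str(f|H_x)=\lambda(f)\,n(Z)=0 .
\]
Lemma \ref{lem:lagrangian} now shows that $\nu\in L_y+(L_z\oplus L_x)$. In other words, there are polynomials $k_x,k_y,k_z$ of bidegree $(0,0)$, commuting with $d_x,d_y,d_z$, such that
\[
k_y(0)=k_z(0)\oplus\big(\nu+k_x(0)\big).
\]
The triple $(G_x+k_x,\,k_y,\,k_z)$ satisfies \eqref{eq:match}, and it defines a solution $G$ of \eqref{eq:G}.

For $\sigma\in\C$ put $d_\sigma=\tau_{\exp\sigma}(d)$ and $G_\sigma=\tau_{\exp\sigma}(G)$. Then $\partial_\sigma d_\sigma=[G_\sigma,d_\sigma]$. In the finite-dimensional algebra of elements of bidegree $(0,0)$, solve the linear differential equation $\partial_\sigma\phi_\sigma=G_\sigma\phi_\sigma$ with $\phi_0=1$. The solution is invertible, and $\phi_\sigma^{-1}d_\sigma\phi_\sigma$ has derivative zero. So $\phi_\sigma$ is an isomorphism from $Z$ to $\tau_{\exp\sigma}Z$.
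\end{proof}

\subsection{Lifting a summand}
A summand of a complex which lifts has no obvious reason to lift. It does so approximately, and this will be enough.

Let $M$ be the sum of the terms of $Z$, regarded as factorizations, with the conventions of \S\ref{subsec:twisted}. In a space of $A$-linear maps, $F^n$ will denote the sum of the components of homological degree at least $n$.

\begin{lemma}\label{lem:approx}
There is an odd endomorphism $D=d_0+d_1+\cdots$ of $M$, with $d_1$ representing $d$, such that $D^2=xyz+\Omega$ with $\Omega\in F^6$.
\end{lemma}
\begin{proof}
Write $X=Z\oplus Z'$, and let $M'$ be the sum of the terms of $Z'$. By hypothesis and \S\ref{subsec:twisted}, there is a twisted complex $(M\oplus M',\widetilde D)$ lifting $X$.

Suppose that the off-diagonal part of $\widetilde D$ lies in $F^j$, where $j=1$ or $2$, and let $o$ be its component of degree $j$. The equation $\widetilde D^2=xyz$ gives $[d_0,o]=0$. If $j=1$, the class of $o$ vanishes because $X$ is the direct sum of $Z$ and $Z'$. If $j=2$, it vanishes by Lemma \ref{lem:homs}, because $o$ is an odd map of factorizations. So $o=[d_0,k]$ for an even off-diagonal $k$ of degree $j$. Conjugation by $1+k$ moves the off-diagonal part into $F^{j+1}$, and does not change $d_0$ or the class of $d_1$.

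We may thus assume that both off-diagonal blocks lie in $F^3$. The diagonal block on $M$ is the required $D$.
\end{proof}

Fix such a $D$. Consider $\End_A(M)$ with the derivation $\delta=[D,-]$. For $Q\in\{\one,B\}$, consider also the left module $\Hom_A(Q,M)$ over it, with $\delta f=Df-(-1)^{|f|}fd_0$. In both cases
\begin{equation}\label{eq:deltasq}
\delta^2F^n\subset F^{n+6}.
\end{equation}

\begin{definition}
In either space, let $\CL^n$ be the set of $f\in F^n$ of parity $n$ such that $\delta f\in F^{n+1}$. The component of such an $f$ in degree $n$ is an even morphism of factorizations. Its class $\bar f$ in $\Endc(Z)$ or $\Homc(Q,Z)$ is called the \emph{symbol} of $f$, and $f$ is called a \emph{lift} of $\bar f$.
\end{definition}

Every element has a lift. We have $\CL^m\CL^n\subset\CL^{m+n}$ and $\delta\CL^n\subset\CL^{n+1}$. The symbol is multiplicative, and it turns $\delta$ into the differential of the hom complex, which we write as $[d,-]$. In particular, $\bar f$ is a chain map whenever $f\in\CL^n$ and $\delta f\in F^{n+2}$.

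\begin{lemma}\label{lem:improve}
Let $f\in\CL^n$ with $\delta f\in F^{n+3}$, and suppose that $\bar f=[d,\bar k]$. Then $\bar k$ has a lift $k\in\CL^{n-1}$ such that $f-\delta k\in\CL^{n+2}$.
\end{lemma}
\begin{proof}
For any lift $k$, the element $f'=f-\delta k\in\CL^n$ has zero symbol, and $\delta f'\in F^{n+3}$ by \eqref{eq:deltasq}. The component of $f'$ in degree $n$ is a $d_0$-boundary. We remove it by adding a term of degree $n$ to $k$. The component in degree $n+1$ is now a $d_0$-cycle, and it is an odd map of factorizations. By Lemma \ref{lem:homs} it is a boundary, and we remove it in the same way. Then $f'\in F^{n+2}$ and $\delta f'\in F^{n+3}$.
\end{proof}

\begin{lemma}\label{lem:d3}
Let $w\in\End_A(M)$ satisfy $w\in\CL^{-3}$ and $\delta w\in\CL^0$. Then the symbol $\omega$ of $\delta w\in\CL^0$ is a chain map, and $\str(\omega|H_Q)=0$ for $Q\in\{\one,B\}$.
\end{lemma}
\begin{proof}
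Both $\bar w$ and $\omega$ are chain maps, since $\delta w\in F^0$ and $\delta^2w\in F^3$.

We define an operator $d_3$ of degree $3$ on $H_Q$, as in a spectral sequence. By Lemma \ref{lem:improve} applied to the zero element, a cycle of degree $n$ in $\Homc(Q,Z)$ has a lift $f$ with $\delta f\in\CL^{n+3}$. The symbol of $\delta f$ is a cycle by \eqref{eq:deltasq}, and we let $d_3\bar f$ be its class. To see that this is well defined, suppose that $\bar f$ is a boundary. Lemma \ref{lem:improve} gives $f=\delta k+f'$ with $k\in\CL^{n-1}$ and $f'\in\CL^{n+2}$. Then $\delta f-\delta f'\in F^{n+5}$, so the symbol of $\delta f$ is the boundary of $\bar f'$.

For $f$ as above, $\delta(wf)=(\delta w)f-w\,\delta f$ lies in $\CL^n$. Taking symbols shows that $\omega=d_3\bar w+\bar wd_3$ on $H_Q$. This is a supercommutator, so its supertrace is zero.
\end{proof}

\subsection{A trace identity}

\begin{proposition}\label{prop:vanishing}
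We have $n(Z)=0$.
\end{proposition}
\begin{proof}
In this proof we write $\bar a,\bar b,\bar c,\bar u$ for the homotopies on $Z$, and keep the plain letters for their lifts.

\emph{Step 1: the identity.}
Applying Lemma \ref{lem:improve} to $x,y,z\in\CL^0$, we get lifts $a,b,c\in\CL^{-1}$ with
\[
\delta a=x+\alpha,\qquad \delta b=y+\beta,\qquad \delta c=z+\gamma,\qquad\qquad \alpha,\beta,\gamma\in\CL^2 .
\]
By \eqref{eq:deltasq}, the elements $\delta\alpha,\delta\beta,\delta\gamma$ lie in $F^5$. So $\bar\alpha,\bar\beta,\bar\gamma$ are chain maps of degree $2$.

Choose a homogeneous $A$-basis of $M$, and let $\partial_z$ act on matrices entry by entry. This is an even derivation of $\End_A(M)$ preserving each $F^n$. Differentiating $D^2=xyz+\Omega$ gives $\delta(\partial_zD)=xy+\partial_z\Omega$. Hence the element
\[
\zeta=\partial_zD-ya+b\alpha\in\CL^{-1}
\]
satisfies $\delta\zeta=\partial_z\Omega+\beta\alpha-b\,\delta\alpha\in F^4$. Its symbol is $-y\bar a=-[d,\bar u]$. By Lemma \ref{lem:improve}, there is a lift $u\in\CL^{-2}$ of $\bar u$ such that
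\[
\theta=\zeta+\delta u\in\CL^1 .
\]
Since $\delta\theta\in F^4$, the symbol $\bar\theta$ is a chain map of degree $1$.

The Leibniz rule gives the following four equalities:
\begin{align*}
\delta(\partial_zc)&=1+\partial_z\gamma-[c,\partial_zD],\\
\delta[c,u]&=[\gamma,u]-[c,\delta u],\\
\delta\big(b[a,c]\big)&=(y+\beta)[a,c]-b[\alpha,c]+b[a,\gamma],\\
[c,\theta]&=[c,\partial_zD]-y[a,c]+[b,c]\alpha+b[\alpha,c]+[c,\delta u].
\end{align*}
Put $w=\partial_zc+[c,u]+b[a,c]\in\CL^{-3}$. Adding the four lines, we obtain
\[
\delta w=1+\partial_z\gamma-[c,\theta]+[\gamma,u]+\beta[a,c]+[b,c]\alpha+b[a,\gamma].
\]
Every term on the right lies in $\CL^0$, and $\partial_z\gamma\in F^2$ has zero symbol there. So Lemma \ref{lem:d3} applies to $w$, with
\begin{equation}\label{eq:omega}
\omega=1-[\bar c,\bar\theta]+[\bar\gamma,\bar u]+\bar\beta\,[\bar a,\bar c]+[\bar b,\bar c]\,\bar\alpha+\bar b\,[\bar a,\bar\gamma].
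\end{equation}

\emph{Step 2: the supertrace on $H_x$.}
Assume that $n(Z)\neq0$. We claim that the last five terms of \eqref{eq:omega} have supertrace zero on $H_x$.

The first two of them are supercommutators of operators which act on $H_x$. Since $x,y,z$ are central, the brackets $[\bar a,\bar c]$, $[\bar b,\bar c]$ and $[\bar a,\bar\gamma]$ are chain maps. Their homological degrees are $-2$, $-2$ and $1$, so their classes lie in $J$. In particular, the next two terms are nilpotent on $H_x$.

It remains to treat $\bar b\,[\bar a,\bar\gamma]$. For any chain map $f$ of a fixed homological degree, $[\bar b,f]$ is again a chain map, and we claim that its class lies in $J$. This is clear unless it has homological degree zero. In that case Lemma \ref{lem:local} gives
\[
\lambda([\bar b,f])\,n(Z)=\str\big([\bar b,f]\,\big|\,H_x\big)=0,
\]
and the claim follows from $n(Z)\neq 0$. By the Leibniz rule, $\bar b$ therefore preserves each subspace $J^iH_x$. Hence $\bar b\,[\bar a,\bar\gamma]$ maps $J^iH_x$ into $J^{i+1}H_x$, and it is nilpotent as well.

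We conclude that $\lambda(\omega)\,n(Z)=\str(\omega|H_x)=n(Z)$, so $\lambda(\omega)=1$. Lemmas \ref{lem:local} and \ref{lem:d3} now give
\begin{equation}\label{eq:chizero}
\chi(H_B)=\chi(H_\one)=0 .
\end{equation}

\emph{Step 3: the $q$-grading.}
Let $\chi_q$ denote the $q$-graded Euler characteristic, and put $v_Q=\chi_q(V_Q)/(1-q^2)$. The differential $\ell$ on $V_B$ is acyclic and lowers the $q$-degree by $2$. Hence $v_B=\chi_q(H_x)$, and $v_B(1)=n(Z)$. Lemma \ref{lem:homs} gives
\[
\chi_q(H_B)=(1+q^2)\,v_B+q\,v_\one,\qquad\qquad
\chi_q(H_\one)=q\,v_B+\frac{1-q^{2N}}{1-q^{2N-2}}\,v_\one .
\]
The first formula shows that $v_\one$ is a Laurent polynomial. Letting $q\to1$ and using \eqref{eq:chizero}, we find
\[
2n(Z)+v_\one(1)=0,\qquad\qquad (N-1)\,n(Z)+N\,v_\one(1)=0 .
\]
These equations imply $(N+1)\,n(Z)=0$, contradicting our assumption.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rescale}]
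By Propositions \ref{prop:obstruction} and \ref{prop:vanishing}, $\tau_t$ preserves the isomorphism class of each minimal indecomposable summand of $X$. It takes the contractible summand to a contractible complex.
\end{proof}

\section{Mutation invariance}

\begin{proof}[Proof of Theorem \ref{thm:reversal}]
Put $X_T=C_T\otimes\Kos(y,z)$. This complex satisfies the hypotheses of Theorem \ref{thm:rescale}. Indeed, tensoring the honest complex of Lemma \ref{lem:lift} with $\Kos(y,z)$ gives a lift of $X_T$. The homotopies $a$ and $u$ come from Lemma \ref{lem:homotopies}, and $b$ and $c$ are the standard homotopies on the Koszul complex. Since $\tau_{-1}$ fixes $y$ and $z$, Lemma \ref{lem:reverse} and Theorem \ref{thm:rescale} give
\[
X_{r(T)}\cong\tau_{-1}X_T\simeq X_T .
\]

Recall that $y$ is null-homotopic on $C_{T'}^\vee$. By Theorem \ref{thm:gluing}, the Poincar\'e polynomial of $H\,\Homc(C_{T'}^\vee,X_T)$ is therefore $1+h^{-1}q^2$ times that of $\Hred_N(\cl(T'T))$. The same holds with the pure tangle $r(T)$ in place of $T$. Cancelling the common factor, we see that the two knots have the same Poincar\'e polynomial.
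\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:slN}]
By Lemma \ref{lem:reverse}, the isomorphism class of $\Hred_N$ does not depend on the orientation. Now combine Theorem \ref{thm:reversal} with Lemma \ref{lem:reduction}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:HHH}]
The reduced triply graded homologies of $K$ and $K'$ are supported on a finite set of triples $(i,j,k)$. For large $N$ the map $(i,j,k)\mapsto(i+Nj,(k-j)/2)$ is injective on this set, and Theorem \ref{thm:ras} applies to both knots. Theorem \ref{thm:slN} then shows that $\Hred{}^{i,j,k}(K)\cong\Hred{}^{i,j,k}(K')$ for all $i,j,k$. Tensoring with the homology of the unknot gives $\HHH(K)\cong\HHH(K')$.
\end{proof}

\begin{thebibliography}{GHMN}

\bibitem[Blo]{Blo} J.~Bloom, \emph{Odd Khovanov homology is mutation invariant}, Math. Res. Lett. 17 (2010), 1--10.

\bibitem[BK]{BK} A.~Bondal and M.~Kapranov, \emph{Enhanced triangulated categories}, Mat. Sb. 181 (1990), 669--683.

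\bibitem[BD]{BD} I.~Burban and Yu.~Drozd, \emph{Derived categories of nodal algebras}, J. Algebra 272 (2004), 46--94.

\bibitem[FM]{FM} B.~Farb and D.~Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem[GH]{GH} E.~Gorsky and M.~Hogancamp, \emph{Hilbert schemes and $y$-ification of Khovanov-Rozansky homology}, Geom. Topol. 26 (2022), 587--678.

\bibitem[GHM]{GHM} E.~Gorsky, M.~Hogancamp and A.~Mellit, \emph{Tautological classes and symmetry in Khovanov-Rozansky homology}, Duke Math. J. 173 (2024).

\bibitem[GHMN]{GHMN} E.~Gorsky, M.~Hogancamp, A.~Mellit and K.~Nakagane, \emph{Serre duality for Khovanov-Rozansky homology}, Selecta Math. 25 (2019).

\bibitem[Gre]{Gre} J.~Greene, \emph{Lattices, graphs, and Conway mutation}, Invent. Math. 192 (2013), 717--750.

\bibitem[Jae]{Jae} T.~Jaeger, \emph{Khovanov-Rozansky homology and Conway mutation}, arXiv:1101.3302.

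\bibitem[Kh]{Kh} M.~Khovanov, \emph{Triply-graded link homology and Hochschild homology of Soergel bimodules}, Internat. J. Math. 18 (2007), 869--885.

\bibitem[KR1]{KR1} M.~Khovanov and L.~Rozansky, \emph{Matrix factorizations and link homology}, Fund. Math. 199 (2008), 1--91.

\bibitem[KR2]{KR2} M.~Khovanov and L.~Rozansky, \emph{Matrix factorizations and link homology II}, Geom. Topol. 12 (2008), 1387--1425.

\bibitem[Kn]{Kn} H.~Kn\"orrer, \emph{Cohen-Macaulay modules on hypersurface singularities I}, Invent. Math. 88 (1987), 153--164.

\bibitem[KWZ1]{KWZ1} A.~Kotelskiy, L.~Watson and C.~Zibrowius, \emph{Immersed curves in Khovanov homology}, arXiv:1910.14584.

\bibitem[KWZ2]{KWZ2} A.~Kotelskiy, L.~Watson and C.~Zibrowius, \emph{Khovanov multicurves are linear}, arXiv:2202.01460.

\bibitem[KWZ3]{KWZ3} A.~Kotelskiy, L.~Watson and C.~Zibrowius, \emph{On mutation invariance in Khovanov homology}, preprint, 2026.

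\bibitem[Kra]{Kra} D.~Krasner, \emph{Equivariant $sl(n)$-link homology}, Algebr. Geom. Topol. 10 (2010), 1--32.

\bibitem[LM]{LM} W.~B.~R.~Lickorish and K.~Millett, \emph{A polynomial invariant of oriented links}, Topology 26 (1987), 107--141.

\bibitem[MV]{MV} M.~Mackaay and P.~Vaz, \emph{The reduced HOMFLY-PT homology for the Conway and the Kinoshita-Terasaka knots}, arXiv:0812.1957.

\bibitem[Ras]{Ras} J.~Rasmussen, \emph{Some differentials on Khovanov-Rozansky homology}, Geom. Topol. 19 (2015), 3031--3104.

\bibitem[We1]{We1} S.~Wehrli, \emph{Khovanov homology and Conway mutation}, arXiv:math/0301312.

\bibitem[We2]{We2} S.~Wehrli, \emph{Mutation invariance of Khovanov homology over $\mathbb{F}_2$}, Quantum Topol. 1 (2010), 111--128.

\bibitem[Wu]{Wu} H.~Wu, \emph{Equivariant colored $\mathfrak{sl}(N)$-homology for links}, J. Knot Theory Ramifications 21 (2012).

\end{thebibliography}

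\end{document}
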